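\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ltwo}{\mathbb{L}_2}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\Ball}{\mathcal{B}}
\newcommand{\post}{\overline{\nu}}
\newcommand{\hth}{\widehat{\theta}}
\newcommand{\tth}{\widetilde{\theta}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cqfd}{\hfill$\square$}

\begin{document}
\title{\bf About the Bernstein--von Mises theorem\\ under Hellinger differentiability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a {\em nonasymptotic} Bernstein--von Mises theorem for $n$ i.i.d.\ observations and a parameter in $\R^d$. The local regularity of the model is described by a modulus of continuity $\omega$ for the $\Ltwo$-derivative of the square root of the density. The log-likelihood need not be smooth, concave or even finite, and no Kullback--Leibler condition is used.

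Under mild global assumptions and for $d\ge\log n$, the expected squared Hellinger distance between the posterior and its Gaussian approximation is at most of order $d\,\omega^2(\sqrt{d/n})$ when $\omega(t)=t^\alpha$, $0<\alpha<1$. The same holds for $\alpha=1$ if the score has four moments, so that $d^2=o(n)$ is then sufficient. These bounds are optimal. Below the resulting critical dimension the posterior mean is efficient. Above it, there are models with the same regularity in which the posterior mean does not even achieve the rate $\sqrt{d/n}$.
\end{abstract}

\section{Introduction}
Our aim is to find out how far the Hellinger geometry of a model determines the frequentist behaviour of the posterior distribution, for a given sample size and a given dimension. The starting point is Birg\'e (2015) who, following Le Cam (1973), derived nonasymptotic concentration of the posterior in a true parametric model from Hellinger conditions alone. Outside this case his bounds involve the Kullback--Leibler divergence, as do those of Ghosal, Ghosh and van der Vaart (2000), and the known way to avoid it in general is to modify the posterior, as in Baraud and Birg\'e (2020). This raises two questions. How large can the dimension be before Hellinger conditions cease to control the ordinary posterior? And, up to this dimension, do they give its shape and not only its radius? We answer both for Hellinger differentiable models.

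Let $\{P_\theta,\,\theta\in\Theta\}$, with $\Theta$ a Borel subset of $\R^d$, be a model with jointly measurable densities $f_\theta$ with respect to a $\sigma$-finite measure $\mu$. We place the origin at the true parameter, so that $\bX=(X_1,\ldots,X_n)$ is a sample from $P=P_0$. The {\em score} is a function $\psi$ with values in $\R^d$ such that
\[
\E[\psi(X_1)]=0\qquad\mbox{and}\qquad\E\left[\psi(X_1)\psi(X_1)^\top\right]=I.
\]
The second identity only means that the coordinates are chosen to make the Fisher information equal to the identity. We set
\[
R_\theta=\sqrt{f_\theta}-\sqrt{f_0}\left(1+\frac{\theta\cdot\psi}{2}\right)
\qquad\mbox{and}\qquad
\omega(r)=\sup_{\theta\ne\theta',\;|\theta|\vee|\theta'|\le r}\frac{\|R_\theta-R_{\theta'}\|}{|\theta-\theta'|},
\]
where $\|\cdot\|$ is the norm of $\Ltwo(\mu)$, with $\omega(r)=+\infty$ if the ball of radius $r$ is not included in $\Theta$. Hellinger differentiability, or differentiability in quadratic mean (Le Cam, 1970), is the property $\|R_\theta\|=o(|\theta|)$. When $\theta\mapsto\sqrt{f_\theta}$ is differentiable in $\Ltwo(\mu)$ around $0$, $\omega$ is the modulus of continuity at $0$ of its derivative, in operator norm. Given a prior $\nu$, we want to compare the posterior $\post$ with
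\[
\gamma={\cal N}\left(\hth,n^{-1}I\right),\qquad\mbox{where}\quad\hth=\frac1n\sum_{i=1}^n\psi(X_i).
\]

For a fixed model, Le Cam's form of the Bernstein--von Mises theorem states that $\post$ and $\gamma$ merge in total variation under Hellinger differentiability, a testing condition and a mild condition on the prior; see van der Vaart (1998, Theorem~10.1). It gives neither a rate nor any information on the role of $d$. The results for growing dimension rely on stronger properties of the log-likelihood. Those of Ghosal (1999, 2000), Boucheron and Gassiat (2009), Belloni and Chernozhukov (2009), Spokoiny (2013) and Panov and Spokoiny (2015) go through a uniform quadratic approximation and need at least $d^3=o(n)$. Katsevich (2023) reached $d^2=o(n)$, up to model dependent factors, for generalized linear models and multinomial data. Her proof, like the bounds on the Laplace approximation of Kasprzak, Giordano and Broderick (2022) and Katsevich and Spokoiny (2025), requires a uniform control of the variations of the Hessian of the observed log-likelihood. Brunel (2026) replaces smoothness by concavity in an asymptotic framework.

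We show that none of this is needed. Theorem~\ref{T-param} below bounds the expected squared Hellinger distance between $\post$ and $\gamma$ essentially by
\[
d\,\kappa^2\!\left(C\sqrt{d/n}\right),\qquad\kappa=\omega+\tau,
\]
where $\tau$ is a Lindeberg term which is itself controlled by $\omega$. This bound is attained, and the same quantity decides whether the posterior mean can be trusted (Theorem~\ref{T-est}). To our knowledge, this is the first bound with optimal dependence on the dimension under assumptions of Le Cam's type.

Under such assumptions we have no uniform control of the likelihood. We work instead with averages under the posterior, using two lemmas. The first allows us to clip the likelihood ratios. The second bounds the posterior second moment of a sum of centered random fields, despite the dependence between the posterior and the data. It is proved by removing two observations, an idea taken from the cavity method (Talagrand, 2011); see S\'aenz and Sur (2026) for another use of leave-one-out arguments for posteriors. Comparing a posterior with a Gaussian distribution through a functional inequality on a convex set is an idea of Kasprzak, Giordano and Broderick (2022), also used by Katsevich (2023). That the constraint $\|\sqrt{f_\theta}\|=1$ provides the quadratic term without second derivatives is explained in Pollard (1997).

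\paragraph{Some notations}
The Hellinger distance is given by $h^2(Q,Q')=\frac12\int(\sqrt{dQ}-\sqrt{dQ'})^2$ and we abbreviate $h(P_\theta,P_{\theta'})$ to $h(\theta,\theta')$. The total variation distance lies between $h^2$ and $\sqrt2\,h$, and $h^2(Q,Q(\cdot|A))\le Q(A^c)$. Closed Euclidean balls are denoted by $\Ball(\theta,r)$, with $\Ball(r)=\Ball(0,r)$, and $v$ always stands for a unit vector. For a function $F$ of one observation, $\E[F]=\int F\,dP$ and $\|F\|_P^2=\E[F^2]$. We set
\[
\ell_\theta=f_\theta/f_0,\qquad q_\theta=\sqrt{\ell_\theta}-1,\qquad\ell_\theta(\bX)=\prod_{i=1}^n\ell_\theta(X_i),
\]
and use the same product notation for other nonnegative functions. A posterior is defined arbitrarily when its normalizing constant vanishes. The value of $C$ may change from line to line. We shall use the Chernoff bounds
\begin{equation}
\Prob\left[\chi^2_d\ge6D\right]\le e^{-D}\;\mbox{ for }D\ge d,\qquad
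\Prob\left[\chi^2_d\le d/4\right]\le\left(e^{3/4}/4\right)^{d/2}\le3/4.
\label{E-chi}
\end{equation}

\section{A toy example}\label{S-toy}
The following example shows where the critical dimension comes from. Call {\em modulus} a continuous, concave and nondecreasing function $\varphi$ on $[0,1]$ with $\varphi(0)=0$ and $\varphi(1)=1$. It satisfies $\varphi(t)\ge t$ and $\varphi(ct)\le c\varphi(t)$ for $c\ge1$. Assume that $d\le n/4$ and set
\[
\rho=\sqrt{d/n}\qquad\mbox{and}\qquad\lambda=d\,\varphi^2(\rho).
\]
Fix a smooth function $b$ from $\R_+$ to $[0,1]$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,+\infty)$. For $0<a\le\rho/2$, let
\[
\eta=a\varphi(a),\qquad\sigma=\left(1-\eta^2\right)^{-1/2},\qquad g(\theta)=\eta\,b(|\theta|/a).
\]
We add an isolated point $*$ to $\R^d$ and consider the model
\begin{equation}
P_\theta=\left(1-g^2(\theta)\right){\cal N}(\sigma\theta,I)+g^2(\theta)\,\delta_*,\qquad\theta\in\Theta=\Ball(1),
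\label{E-toy}
\end{equation}
with the uniform prior. The height $\eta$ has been chosen so that $\omega\le K\varphi$ for a universal constant $K$, as we shall check in Lemma~\ref{L-toy}.

Take $a=\rho/2$, so that $n\eta^2\ge\lambda/16$. With probability at least $1-e^{-\lambda/16}$, one of the observations equals $*$, and then $\post(\Ball(a))=1$. But Anderson's inequality and (\ref{E-chi}) give $\gamma(\Ball(a))\le3/4$, whatever the center of $\gamma$. On this event $h^2(\post,\gamma)\ge1-\sqrt{3/4}\ge1/8$, and we have proved:

\begin{proposition}\label{P-toy}
In the model (\ref{E-toy}) with $a=\rho/2$,
\[
\E\left[h^2(\post,\gamma)\right]\ge\left(1-e^{-\lambda/16}\right)/8,
\]
and this remains true if $\hth$ is replaced by any other statistic.
\end{proposition}
Thus $\lambda$ is, in order of magnitude, the expected number of observations at which the likelihood may vanish on most of the relevant part of the parameter space. We shall see that, when this number is small, nothing else goes wrong.

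\section{Gaussian approximation of the posterior distribution}
\subsection{Our assumptions}
Together with $\omega$, we use the nondecreasing functions $\tau$ and $\kappa$ defined by
\[
\tau^2(r)=\sup_{|v|=1}\E\left[(v\cdot\psi)^2\min\left\{1,r^2(v\cdot\psi)^2\right\}\right]
\qquad\mbox{and}\qquad\kappa(r)=\omega(r)+\tau(r).
\]
We also need their analogues for a bounded convex Borel set $B\subset\Theta$ which contains $0$ and has a nonempty interior. Let $\omega_B$ be the Lipschitz constant of $\theta\mapsto R_\theta\in\Ltwo(\mu)$ on $B$,
\[
\tau_B^2=\sup_{\theta\in B,\,|v|=1}\E\left[(v\cdot\psi)^2\min\left\{1,q_\theta^2\right\}\right]
\qquad\mbox{and}\qquad\kappa_B=\omega_B+\tau_B.
\]
No separate moment assumption is required to control $\tau$, because the positivity of the densities already constrains the tails of the score. The next lemma is proved in Section~\ref{S-proofs}.

\begin{lemma}\label{L-tau}
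If $\Ball(r)\subset\Theta$, then $\kappa_{\Ball(r)}\le3\kappa(r)$. Moreover, for all $r>0$,
\begin{equation}
\frac{r^2}{1+r^2}\le\tau^2(r)\le2^{10}\,r^2\int_{4r}^{+\infty}\min\left\{1,\omega^2(t)\right\}\frac{dt}{t^3}.
\label{E-tau}
\end{equation}
\end{lemma}
In particular $\kappa$ tends to zero with $\omega$. If $\omega(t)=O(t^\alpha)$, then $\kappa(r)=O(r^\alpha)$ for $\alpha<1$ and $\kappa(r)=O(r\sqrt{\log(1/r)})$ for $\alpha=1$. The logarithm disappears if $\sup_v\E[(v\cdot\psi)^4]\le K$, since then $\tau(r)\le\sqrt K\,r$.

These local quantities are the only features of the model that enter Theorem~\ref{T-local}. To deal with the remote parts of the parameter space in Section~\ref{S-param}, we add two rough global conditions, which involve a constant $K\ge1$.

\begin{assumption}\label{A-model}
The ball $\Ball(1/K)$ is included in $\Theta$ and, for all $\theta,\theta'\in\Theta$,
\[
h(\theta,\theta')\le K|\theta-\theta'|\qquad\mbox{and}\qquad h(\theta,0)\ge K^{-1}\min\{|\theta|,1\}.
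\]
\end{assumption}

\begin{assumption}\label{A-prior}
On $\Ball(1/K)$, the prior $\nu$ has a density $p$ such that $\log p$ is $L$-Lipschitz. Moreover $p(0)\ge n^{-Kd}$ and $\int\exp\left(n^{-K}|\theta|\right)d\nu(\theta)\le K$.
\end{assumption}
For instance, a Gaussian prior with covariance $I$, centered within distance $O(\sqrt d)$ of the true parameter, satisfies Assumption~\ref{A-prior} with $L=O(\sqrt d)$ when $d\le n$ and $n\ge2$.

\subsection{A basic approximation result}
Our first theorem, to be proved in Section~\ref{S-proofs}, compares $\post_B=\post(\cdot|B)$ with the posterior that a Gaussian shift experiment would produce.

\begin{theorem}\label{T-local}
Let $B$ be as above, with $\omega_B\le1$, and $r=\sup_{\theta\in B}|\theta|$. Assume that the prior has on $B$ a density proportional to $\exp(U-V)$, where $U$ is $L$-Lipschitz and $V(\theta)-\theta^\top\Lambda\theta/2$ is finite and convex for some positive semidefinite matrix $\Lambda$. Let $\gamma_B$ be the probability on $B$ with density proportional to $\exp[-n|\theta-\hth|^2/2-V(\theta)]$ and
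\[
d_\Lambda={\rm tr}\left[(I+\Lambda/n)^{-1}\right]\le d.
\]
Then, for universal constants $C$ and $C_1>0$,
\begin{equation}
\E\left[h^2(\post_B,\gamma_B)\right]\le C\left[\kappa_B^2\left(d_\Lambda+nr^2\right)+\frac{L^2}{n}\right]
\label{E-local}
\end{equation}
and
\begin{equation}
\Prob\left[\int_B\ell_\theta(\bX)\,d\nu(\theta)<\frac{\nu(B)}{2}\,e^{-C_1nr^2}\right]\le C\kappa_B^2nr^2+e^{-nr^2}.
\label{E-evidence}
\end{equation}
\end{theorem}
The log-concave part of the prior is arbitrary and the true parameter may lie on the boundary of $B$. The dimension only appears through $d_\Lambda$. If $\kappa_B=O(r)$ and $d_\Lambda=O(nr^2)$, the first term in (\ref{E-local}) is $O(nr^4)$, however large $d$ is. As for (\ref{E-evidence}), it is the lower bound on the denominator of the posterior which is usually derived from the prior mass of Kullback--Leibler neighbourhoods.

\section{The case of a parametric model}\label{S-param}
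We can now state our main result.

\begin{theorem}\label{T-param}
Under Assumptions~\ref{A-model} and \ref{A-prior}, there is a constant $C$, depending only on $K$, such that, for all $n\ge1$ and $D\ge d$,
\begin{equation}
\E\left[h^2(\post,\gamma)\right]\le C\left[D\,\kappa^2\!\left(C\sqrt{D/n}\right)+\frac{L^2}{n}+e^{-D}\right].
\label{E-main}
\end{equation}
\end{theorem}
The proof uses the following form of a lemma of Le Cam (1986, Lemma~2 page~477), which is also recalled in Birg\'e (2015, Section~6.2). If $A\subset\Theta$ is a Borel set and $h(\theta,\theta')\le s<h(\theta',0)$ for some $\theta'$ and all $\theta\in A$, then
\begin{equation}
\E\left[\left(\int_A\ell_\theta(\bX)\,d\nu(\theta)\right)^{1/2}\right]\le\sqrt{\nu(A)}\,\exp\left[-n\left(h(\theta',0)-s\right)^2\right].
\label{E-LeCam}
\end{equation}
We shall sum such bounds over a partition, as in Walker (2004).

\medskip\noindent{\em Proof of Theorem~\ref{T-param}:}
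Let $\rho=\sqrt{D/n}$ and $r=M\rho$, where $M=M(K)\ge3$ will be chosen below, and set
\[
\varepsilon^2=D\kappa^2(3r)+L^2/n+e^{-D}.
\]
Since $h\le1$, we may assume that $\varepsilon$ is smaller than any given $\varepsilon_0(K,M)>0$. By the lower bound in (\ref{E-tau}), we may then assume that
\[
3r\le1/K,\qquad\omega(3r)\le1,\qquad L\le\sqrt n,\qquad D\le\sqrt n,
\]
and that $D$, hence $n$, is as large as we wish.

\smallskip\noindent{\em Step 1: localization.} Let
\[
T=\frac{1}{\nu(\Ball(\rho))}\int_{|\theta|>r}\left(1+n|\theta|^2\right)\ell_\theta(\bX)\,d\nu(\theta).
\]
We claim that, with $C_1$ as in (\ref{E-evidence}) and for a suitable $M$,
\begin{equation}
\E\left[\sqrt T\right]\le3e^{-(C_1+2)D}.
\label{E-T}
\end{equation}
Consider the shells $S_t=\{\theta\in\Theta,\;t<|\theta|\le2t\}$ for $t=2^jr\le n^{K+1}$, $j\ge0$, and let $t'=\min\{t,1\}$. By a comparison of volumes, $S_t$ can be partitioned into at most $(9K^2t/t')^d$ cells, each one within Euclidean distance $t'/(2K^2)$ of a point of $S_t$. By Assumption~\ref{A-model}, (\ref{E-LeCam}) applies to each cell with $s=t'/(2K)$ and $h(\theta',0)\ge t'/K$. Since the square root is subadditive, the contribution of $S_t$ to $\E[\sqrt T]$ is at most
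\begin{equation}
\left(1+4nt^2\right)^{1/2}\left(\frac{9K^2t}{t'}\right)^d\left(\frac{\nu(S_t)}{\nu(\Ball(\rho))}\right)^{1/2}\exp\left[-\frac{nt'^2}{4K^2}\right].
\label{E-shell}
\end{equation}

If $2t\le1/K$, write $t=y\rho$. Then $\nu(S_t)/\nu(\Ball(\rho))\le(2y)^de^{3Lt}\le(2y)^de^{3Dy}$, and (\ref{E-shell}) is bounded by $\exp[D(Cy-y^2/(4K^2))]$ with $C$ independent of $M$. We fix $M$ so large that the sum of these bounds over $y=2^jM$ does not exceed $e^{-(C_1+2)D}$.

If $2t>1/K$, we use the fact that $\Ball(\rho)$ contains a cube of side $n^{-1/2}$, so that
\[
\nu(\Ball(\rho))\ge p(0)e^{-L\rho}n^{-d/2}\ge n^{-(K+1)d}e^{-D}.
\]
There are at most $C\log n$ such shells, and each contributes at most $n^{CD}\exp[-n/(16K^4)]$.

Finally, $\E[\ell_\theta(\bX)]\le1$ and Assumption~\ref{A-prior} gives $\int_{|\theta|>n^{K+1}}(1+n|\theta|^2)\,d\nu(\theta)\le e^{-n/2}$ for large $n$. By Jensen's inequality, this last region contributes at most $n^{CD}e^{-n/4}$. Since $D\le\sqrt n$ and $n$ is large, (\ref{E-T}) follows.

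By Markov's inequality, $T\le e^{-(C_1+2)D}$ except with probability $3e^{-D}$. Combining this with (\ref{E-evidence}) for $B=\Ball(\rho)$ and Lemma~\ref{L-tau}, we get an event $\Omega_1$, with $\Prob[\Omega_1^c]\le C\varepsilon^2$, on which
\begin{equation}
\int_{|\theta|>r}\left(1+n|\theta|^2\right)d\post(\theta)\le2e^{-2D}\le e^{-D}.
\label{E-tail}
\end{equation}

\smallskip\noindent{\em Step 2: localization of $\hth$.} Let $B=\Ball(3r)$. Theorem~\ref{T-local}, with $V=0$, $\Lambda=0$ and $U=\log p$, gives $\gamma_B=\gamma(\cdot|B)$ and
\begin{equation}
\E\left[h^2(\post_B,\gamma_B)\right]\le C\varepsilon^2.
\label{E-B}
\end{equation}
Suppose that $|\hth|>2r$ and let $v=\hth/|\hth|$. For $\theta\in\Ball(r)$, the point $\theta+rv$ belongs to $B$ and $|\theta+rv-\hth|^2\le|\theta-\hth|^2-r^2$. Hence $\gamma_B(\Ball(r))\le e^{-nr^2/2}\le1/4$. On $\Omega_1$, we also have $\post_B(\Ball(r))\ge3/4$, so that $h^2(\post_B,\gamma_B)\ge1/8$. By (\ref{E-B}), the event $\Omega_2=\Omega_1\cap\{|\hth|\le2r\}$ therefore satisfies $\Prob[\Omega_2^c]\le C\varepsilon^2$.

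\smallskip\noindent{\em Step 3: conclusion.} On $\Omega_2$, $\post(B^c)\le e^{-D}$ by (\ref{E-tail}) and $\gamma(B^c)\le\Prob[\chi^2_d\ge M^2D]\le e^{-D}$ by (\ref{E-chi}). Thus $h^2(\post,\gamma)\le3h^2(\post_B,\gamma_B)+6e^{-D}$ on this event, and (\ref{E-main}) follows from (\ref{E-B}).\cqfd

\medskip
Taking $D=d\vee\log n$ and using Lemma~\ref{L-tau}, we obtain the following bound. It is trivial when $C\sqrt{D/n}>1/K$, so only the values of $\omega$ on $[0,1/K]$ matter.

\begin{corollary}\label{C-Holder}
Let Assumptions~\ref{A-model} and \ref{A-prior} hold and $\omega(t)\le Kt^\alpha$ for $t\le1/K$. Assume either that $0<\alpha<1$, or that $\alpha=1$ and $\sup_v\E[(v\cdot\psi)^4]\le K$. Then
\[
\E\left[h^2(\post,\gamma)\right]\le C(K,\alpha)\left[\frac{(d\vee\log n)^{1+\alpha}}{n^\alpha}+\frac{L^2}{n}\right].
\]
For $\alpha=1$ and without the moment condition, the same bound holds with the first term multiplied by $\log(en)$.
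\end{corollary}

\paragraph{Interpretation}
Let $\varphi$ be a modulus and $K$ be large enough. Consider all models and priors that satisfy our two assumptions with $L=0$ and $\kappa\le K\varphi$ on $[0,1/K]$. Theorem~\ref{T-param} with $D=d$, Proposition~\ref{P-toy} and Lemma~\ref{L-toy} show that, for $\log n\le d\le n/4$, the supremum over this class satisfies
\[
\sup\,\E\left[h^2(\post,\gamma)\right]\asymp\min\left\{1,\;d\,\varphi^2\!\left(\sqrt{d/n}\right)\right\},
\]
with constants depending only on $K$. For $\varphi(t)=t^\alpha$, the critical dimension is $n^{\alpha/(1+\alpha)}$. This is a worst case statement: particular models allow larger dimensions, as in Bontemps (2011). We do not claim that the logarithms in Corollary~\ref{C-Holder} are necessary.

When the bound (\ref{E-main}) tends to zero, so does $\tau(n^{-1/2})$, which is Lindeberg's condition for $\sqrt n\,v\cdot\hth$. Equal-tailed credible intervals for any linear form then have asymptotically their nominal coverage.

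The model may also be slightly wrong. If the $X_i$ have distribution $P^*$, then $\E^*[F]\le2\E[F]+4nh^2(P^*,P)$ for any statistic $F$ with values in $[0,1]$, by the triangle inequality in $\Ltwo$. Hence (\ref{E-main}) holds under $P^*$ with the additional term $nh^2(P^*,P)$.

\paragraph{An application to regression}
Let $X_1=(W,Y)$ with $Y=\theta\cdot W+\xi$, where the error $\xi$ is independent of $W$ and has a known density $f=u^2$ with finite Fisher information $4\|u'\|^2$. Normalize $W$ so that $4\|u'\|^2\E[WW^\top]=I$, and assume that $\E[(v\cdot W)^4]$ is bounded uniformly in $v$ and $d$. Then $h^2(\theta,\theta')=\E[H((\theta-\theta')\cdot W)]$, where $H(s)=\|u(\cdot-s)-u\|^2/2$ lies between $c_f\min\{s^2,1\}$ and $\|u'\|^2s^2/2$. With the Paley--Zygmund inequality, this gives Assumption~\ref{A-model} with $K$ independent of $d$. If $\|u'(\cdot-s)-u'\|\le C|s|^\alpha$, the Cauchy--Schwarz inequality yields
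\[
\omega^2(t)\le C\sup_{|\theta|\le t,\,|v|=1}\E\left[(v\cdot W)^2|\theta\cdot W|^{2\alpha}\right]\le Ct^{2\alpha}.
\]
For priors satisfying Assumption~\ref{A-prior} with $L^2=o(n)$, the Bernstein--von Mises theorem therefore holds under the following conditions.
\begin{center}
\begin{tabular}{lcc}
Distribution of the errors&$\alpha$&Condition\\\hline
Cauchy, Student, logistic, Gamma with shape $k>4$&$1$&$d=o(n^{1/2})$\\
Laplace&$1/2$&$d=o(n^{1/3})$\\
Gamma with shape $2<k<4$&$k/2-1$&$d=o(n^{1-2/k})$
\end{tabular}
\end{center}
With Gamma errors and a symmetric design, the Kullback--Leibler divergence of $P$ from $P_\theta$ is infinite for every $\theta\ne0$. No result based on Kullback--Leibler neighbourhoods applies to this model.

\section{Behaviour of Bayes estimators}
Let $\tth=\int\theta\,d\post(\theta)$ be the Bayes estimator for the quadratic loss. Our benchmark is the efficient linear statistic $\hth$, for which $n\E[|\hth|^2]=d$.

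\begin{theorem}\label{T-est}
i) Under the assumptions of Theorem~\ref{T-param}, $\E[\min\{1,n|\tth-\hth|^2/D\}]$ is also bounded by the right-hand side of (\ref{E-main}).

ii) There are universal constants $K$, $C$ and $\lambda_0$ with the following property. Let $\varphi$ be a modulus, $d\log n\le n$, $d\le n/4$ and $\lambda=d\varphi^2(\sqrt{d/n})\ge\lambda_0$. There exists a model on $\Ball(1)$ which, with the uniform prior, satisfies Assumptions~\ref{A-model} and \ref{A-prior} and $\kappa\le K\varphi$ on $[0,1]$, and for which
\[
\Prob\left[n|\tth|^2\ge\frac{d\log\lambda}{256}\right]\ge1-2e^{-\sqrt\lambda},
\]
although some estimator has a quadratic risk bounded by $Cd/n$ on the whole model.
\end{theorem}
Consider for instance $\varphi(t)=t$ and $d\to+\infty$. If $d^2/n\to0$ and $L^2/n\to0$, then $\tth-\hth=o_P(\sqrt{d/n})$ in every model of the class. If $d^2/n\to+\infty$, the squared error of $\tth$ may exceed $d/n$ by a factor of order $\log(d^2/n)$. Some additional assumption on the likelihood ratios, such as the Kullback--Leibler condition of Birg\'e (2015), is then unavoidable.

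\medskip\noindent{\em Proof of i):}
We keep the notation and the reductions of the proof of Theorem~\ref{T-param}. On $\Omega_2$, (\ref{E-tail}) gives $n\int|\theta-\hth|^2d\post(\theta)\le CD$. Writing $d\post-d\gamma=(\sqrt{d\post}-\sqrt{d\gamma})(\sqrt{d\post}+\sqrt{d\gamma})$ and using the Cauchy--Schwarz inequality, we get on this event
\[
\sqrt n\,|\tth-\hth|=\left|\int\sqrt n\,(\theta-\hth)\,(d\post-d\gamma)\right|\le\sqrt2\,h(\post,\gamma)\left(\sqrt{CD}+\sqrt d\right).
\]
We conclude with Theorem~\ref{T-param} and $\Prob[\Omega_2^c]\le C\varepsilon^2$.

\medskip\noindent{\em Proof of ii):}
We add a second bump to the toy example. Let $\rho=\sqrt{d/n}$ and choose $a<\rho$ such that $\eta=a\varphi(a)$ satisfies $n\eta^2=\sqrt\lambda$. By concavity,
\[
\sqrt\lambda=\frac{\rho^2\varphi^2(\rho)}{a^2\varphi^2(a)}\le\left(\frac\rho a\right)^4,
\qquad\mbox{hence}\qquad a\le\lambda^{-1/8}\rho.
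\]
Let $M=\sqrt{\log\lambda}/8$ and $|\theta_1|=M\rho$. Note that $\lambda\le d\le n$. For $\lambda_0$ large enough, $a\le\rho/2$, $M\ge3$ and $(M+1)\rho\le1$. We use the model (\ref{E-toy}) with
\begin{equation}
g(\theta)=\eta\left[b(|\theta|/a)+b(|\theta-\theta_1|/\rho)\right].
\label{E-twobumps}
\end{equation}
It has the required regularity by Lemma~\ref{L-toy}.

Let $N$ be the number of observations equal to $*$ and $Z$ the sum of the others. The likelihood is proportional to
\[
g^{2N}(\theta)\left(1-g^2(\theta)\right)^{n-N}\exp\left[\sigma\theta\cdot Z-(n-N)\sigma^2|\theta|^2/2\right].
\]
With probability at least $1-e^{-\sqrt\lambda}-e^{-d}$, we have $N\ge1$ and $|Z|^2\le6nd$, hence $\sigma\rho|Z|\le3d$. On this event the likelihood vanishes outside $\Ball(a)\cup\Ball(\theta_1,\rho)$, and it is at most $\eta^{2N}e^{3d}$ on $\Ball(a)$. Since $(1-\eta^2)^n\ge e^{-2\sqrt\lambda}\ge e^{-2d}$, it is at least
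\[
\eta^{2N}\exp\left[-2d-3(M+1)d-(M+1)^2d\right]
\]
on $\Ball(\theta_1,\rho/2)$. As $M^2+5M+9\le4M^2$, it follows that, for large $\lambda_0$,
\[
\post(\Ball(a))\le\left(\frac{2a}{\rho}\right)^de^{4M^2d}\le\left(2\lambda^{-1/16}\right)^d\le2^{-d}.
\]
Therefore $\post(\Ball(\theta_1,\rho))\ge1-2^{-d}$ and $|\tth|\ge M\rho/2$, which is the announced bound.

Finally, consider the projection onto $\Ball(1)$ of $Z/[\sigma(n-N)]$, with the value $0$ if $N=n$. Under any $P_\theta$, $N$ is binomial with parameter at most $1/16$, so the quadratic risk of this estimator is at most $Cd/n$.\cqfd

\section{Proofs}\label{S-proofs}
\subsection{Two lemmas about posterior distributions}
In this subsection, $\nu$ is an arbitrary probability on the parameter set and $m_\theta(x)$ is a jointly measurable function with values in $[4/5,6/5]$. We denote by $\pi$ the random probability proportional to $m_\theta(\bX)\,d\nu(\theta)$.

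\begin{lemma}\label{L-perturb}
If $\E[|\ell_\theta-m_\theta|]\le\delta$ for all $\theta$, then
\[
\Delta=\frac{\int|\ell_\theta(\bX)-m_\theta(\bX)|\,d\nu(\theta)}{\int m_\theta(\bX)\,d\nu(\theta)}
\qquad\mbox{satisfies}\qquad\E[\min\{1,\Delta\}]\le4n\delta.
\]
Moreover $h^2(\post,\pi)\le\min\{1,\Delta\}$.
\end{lemma}
{\em Proof:} For $J\subset\{1,\ldots,n\}$, let $\pi_J$ be proportional to $\prod_{i\notin J}m_\theta(X_i)\,d\nu(\theta)$. We expand the product of the terms $m_\theta(X_i)+(\ell_\theta-m_\theta)(X_i)$ and use
\[
\int m_\theta(\bX)\,d\nu(\theta)\ge2^{-|J|}\int\prod_{i\notin J}m_\theta(X_i)\,d\nu(\theta)
\]
to get
\[
\Delta\le\sum_{J\ne\emptyset}2^{|J|}\int\prod_{i\in J}|\ell_\theta-m_\theta|(X_i)\,d\pi_J(\theta).
\]
Since $\pi_J$ is independent of $(X_i)_{i\in J}$, $\E[\Delta]\le(1+2\delta)^n-1$. This is at most $4n\delta$ if $2n\delta\le1$, and otherwise there is nothing to prove.

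The two normalizing constants differ by at most the numerator of $\Delta$. Hence $\int|d\post-d\pi|\le2\Delta$, which gives the last assertion. If the normalizing constant of $\post$ vanishes, then $\Delta=1$ and this assertion is trivial.\cqfd

\begin{lemma}\label{L-cavity}
Let $Y_\theta(x)$ be jointly measurable with values in $\R^d$. Assume that, for $\nu$-almost all $\theta$,
\[
\E[Y_\theta]=0,\qquad\E\left[Y_\theta Y_\theta^\top\right]\preceq\Sigma\qquad\mbox{and}\qquad\|m_\theta-1\|_P\le s.
\]
Then
\[
\E\left[\int\left|\sum_{i=1}^nY_\theta(X_i)\right|^2d\pi(\theta)\right]\le\frac{3n}{2}\,{\rm tr}(\Sigma)+28\,n^2s^2\|\Sigma\|_{\rm op}.
\]
\end{lemma}
{\em Proof:} Since $\pi\le(3/2)\pi_{\{1\}}$ and $\pi_{\{1\}}$ is independent of $X_1$, each of the $n$ diagonal terms is at most $(3/2)\,{\rm tr}(\Sigma)$.

For the other terms, we argue conditionally on $X_3,\ldots,X_n$, so that $\pi'=\pi_{\{1,2\}}$ is fixed. Set
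\[
\overline m(x)=\int m_t(x)\,d\pi'(t),\qquad e_\theta(x)=\frac{m_\theta(x)}{\overline m(x)}-1,\qquad
\Gamma=\int e_t(X_1)e_t(X_2)\,d\pi'(t).
\]
Then $|e_\theta|\le1/2$, $|\Gamma|\le1/4$ and $\E[e_\theta^2]\le(5/4)^2(2s)^2\le7s^2$. Since $\int e_t(x)\,d\pi'(t)=0$,
\[
d\pi(\theta)=\frac{(1+e_\theta(X_1))(1+e_\theta(X_2))}{1+\Gamma}\,d\pi'(\theta).
\]
We expand $(1+\Gamma)^{-1}=\sum_{k\ge0}(-\Gamma)^k$ and write $\Gamma^k$ as a $k$-fold integral. The series converges uniformly and $X_1,X_2$ are i.i.d., so Fubini's theorem shows that the conditional expectation of $\int Y_\theta(X_1)\cdot Y_\theta(X_2)\,d\pi(\theta)$ equals
\begin{equation}
\sum_{k\ge0}(-1)^k\int\left|\E\left[Y_\theta\,(1+e_\theta)\prod_{j=1}^ke_{t_j}\right]\right|^2d\pi'(\theta)\,d\pi'(t_1)\cdots d\pi'(t_k).
\label{E-series}
\end{equation}
For any real function $F$,
\[
|\E[Y_\theta F]|^2=\sup_v\left(\E[(v\cdot Y_\theta)F]\right)^2\le\|\Sigma\|_{\rm op}\,\E[F^2].
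\]
For $k=0$, $\E[Y_\theta(1+e_\theta)]=\E[Y_\theta e_\theta]$ and the corresponding term is at most $7s^2\|\Sigma\|_{\rm op}$. For $k\ge1$, we bound all the factors except $e_{t_1}$ by their suprema and get at most $(9/4)\,4^{1-k}\times7s^2\|\Sigma\|_{\rm op}$. Hence (\ref{E-series}) is bounded by $28s^2\|\Sigma\|_{\rm op}$.\cqfd

\subsection{Proof of Theorem~\ref{T-local}}
We replace $\nu$ by $\nu(\cdot|B)$ and write $\omega,\tau,\kappa$ for $\omega_B,\tau_B,\kappa_B$. All constants are universal. Let
\[
\Phi(x)=x^2\min\{1,x^2\}\qquad\mbox{and}\qquad z_\theta=R_\theta/\sqrt{f_0}.
\]
Then, $P$-almost surely, $q_\theta=\theta\cdot\psi/2+z_\theta$. Since $R_0=0$, we have, for $\theta\in B$,
\begin{equation}
\|z_\theta\|_P\le\|R_\theta\|\le\omega r,\qquad\|q_\theta\|_P\le3r/2
\label{E-q}
\end{equation}
and
\begin{equation}
\E[\Phi(q_\theta)]\le\frac12\E\left[(\theta\cdot\psi)^2\min\{1,q_\theta^2\}\right]+2\|z_\theta\|_P^2\le2\kappa^2r^2.
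\label{E-Phi}
\end{equation}

\paragraph{Clipping the likelihood ratios}
Let $\chi$ be the projection of $\R$ onto $[-1/11,1/11]$ and $m_\theta=(1+\chi(q_\theta))^2\in[4/5,6/5]$. The functions $m_\theta$ and $\ell_\theta=(1+q_\theta)^2$ coincide when $|q_\theta|\le1/11$, so that $|\ell_\theta-m_\theta|\le C\Phi(q_\theta)$. Also $|m_\theta-1|\le3|q_\theta|$. Consequently
\begin{equation}
\E[|\ell_\theta-m_\theta|]\le\delta=C\kappa^2r^2\qquad\mbox{and}\qquad\|m_\theta-1\|_P\le5r.
\label{E-m}
\end{equation}
With $\pi$ as in the previous subsection, Lemma~\ref{L-perturb} gives
\begin{equation}
\E\left[h^2(\post_B,\pi)\right]\le C\kappa^2nr^2.
\label{E-clip}
\end{equation}

We can already prove (\ref{E-evidence}). Since $\sqrt{f_\theta}=R_\theta$ on $\{f_0=0\}$, $\E[\ell_\theta]\ge1-\omega^2r^2$. Using the identity $1/m=1-(m-1)+(m-1)^2/m$, (\ref{E-m}) and $\kappa\le2$, we get $\E[1/m_\theta]\le1+C_0r^2$. By Jensen's inequality,
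\[
\E\left[\left(\int m_\theta(\bX)\,d\nu(\theta)\right)^{-1}\right]\le\int\left(\E[1/m_\theta]\right)^nd\nu(\theta)\le e^{C_0nr^2}.
\]
Hence $\int m_\theta(\bX)\,d\nu\ge e^{-(C_0+1)nr^2}$ except with probability $e^{-nr^2}$. Moreover $\int\ell_\theta(\bX)\,d\nu\ge\frac12\int m_\theta(\bX)\,d\nu$ unless $\Delta>1/2$, which has probability at most $8n\delta$. This gives (\ref{E-evidence}) with $C_1=C_0+1$.

\paragraph{The score of the clipped likelihood}
All derivatives with respect to $\theta$ are weak derivatives on the interior $B^\circ$ of $B$. The difference quotients of $\theta\mapsto R_\theta$ have norm at most $\omega$ in $\Ltwo(\mu)$. By weak compactness in $\Ltwo(d\theta\otimes\mu)$ and Fubini's theorem, $\theta\mapsto R_\theta(x)$ therefore belongs to the Sobolev space $H^1(B^\circ)$ for $\mu$-almost all $x$. Its gradient has a jointly measurable version such that $\|\partial_vR_\theta\|\le\omega$ for almost all $\theta$ and all $v$. The statements below hold for almost all $\theta$. We have
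\[
\partial_vq_\theta=v\cdot\psi/2+\partial_vz_\theta,\qquad\|\partial_vz_\theta\|_P\le\omega,\qquad\|\partial_vq_\theta\|_P\le3/2.
\]
Differentiating $\|\sqrt{f_\theta}\|^2=1$ and isolating the set $\{f_0=0\}$, we get
\begin{equation}
\left|\E\left[(1+q_\theta)\,\partial_vq_\theta\right]\right|=\left|\int_{\{f_0=0\}}R_\theta\,\partial_vR_\theta\,d\mu\right|\le\omega^2r.
\label{E-norm}
\end{equation}
By the chain rule in Sobolev spaces,
\[
S_\theta=\nabla\log m_\theta=2w(q_\theta)\nabla q_\theta,\qquad\mbox{where}\quad w(q)=\frac{\one_{\{|q|<1/11\}}}{1+q}.
\]
The function $w$ is bounded and satisfies
\[
|w(q)-1|\le C\min\{1,|q|\}\qquad\mbox{and}\qquad w(q)=1-q+w_1(q)\quad\mbox{with}\quad w_1^2\le C\Phi.
\]
Since $S_\theta-\psi=(w(q_\theta)-1)\psi+2w(q_\theta)\nabla z_\theta$, the first property and the definition of $\tau_B$ give
\begin{equation}
\|v\cdot(S_\theta-\psi)\|_P\le C\kappa.
\label{E-var}
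\end{equation}
The second property gives
\[
\E[v\cdot S_\theta]=2\E\left[(1+q_\theta)\,\partial_vq_\theta\right]-4\E\left[q_\theta\,\partial_vq_\theta\right]+2\E\left[w_1(q_\theta)\,\partial_vq_\theta\right].
\]
The first and third terms are bounded in absolute value by $C\kappa r$, according to (\ref{E-norm}) and (\ref{E-Phi}). As to the second one,
\[
4\E\left[q_\theta\,\partial_vq_\theta\right]=\E\left[(\theta\cdot\psi+2z_\theta)(v\cdot\psi+2\partial_vz_\theta)\right]
\]
differs from $\theta\cdot v$ by at most $8\omega r$. Taking the supremum over $v$, we conclude that
\begin{equation}
\beta_\theta=\E[S_\theta]+\theta\qquad\mbox{satisfies}\qquad|\beta_\theta|\le C\kappa r.
\label{E-bias}
\end{equation}

\paragraph{Comparison of $\pi$ with $\gamma_B$}
Let $H=nI+\Lambda$. The probability $\gamma_B$ has a density $e^{-W}$ on the convex set $B$, with $W(\theta)-\theta^\top H\theta/2$ convex. The inequality of Brascamp and Lieb (1976, Theorem~4.1), extended by the usual approximation, then states that
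\[
{\rm Var}_{\gamma_B}(G)\le\int\left|H^{-1/2}\nabla G\right|^2d\gamma_B\qquad\mbox{for all }G\in H^1(B^\circ).
\]
We apply it to $G=\sqrt{d\pi/d\gamma_B}$, which is proportional to
\[
\prod_{i=1}^n\left(1+\chi(q_\theta(X_i))\right)\,\exp\left[\frac{U(\theta)}{2}+\frac{n|\theta-\hth|^2}{4}\right].
\]
Almost surely, this is a product of bounded functions of $H^1(B^\circ)$, hence an element of this space. Since $h^2(\pi,\gamma_B)=1-\int G\,d\gamma_B\le1-(\int G\,d\gamma_B)^2={\rm Var}_{\gamma_B}(G)$,
\[
h^2(\pi,\gamma_B)\le\frac14\int\left|H^{-1/2}\nabla\log\frac{d\pi}{d\gamma_B}\right|^2d\pi.
\]
Set $Y_\theta=H^{-1/2}(S_\theta-\psi-\E[S_\theta])$. Then
\[
H^{-1/2}\nabla\log\frac{d\pi}{d\gamma_B}(\theta)=\sum_{i=1}^nY_\theta(X_i)+nH^{-1/2}\beta_\theta+H^{-1/2}\nabla U(\theta).
\]
By (\ref{E-var}) and (\ref{E-m}), Lemma~\ref{L-cavity} applies with $s=5r$ and $\Sigma=C\kappa^2H^{-1}$. Here ${\rm tr}(H^{-1})=d_\Lambda/n$ and $\|H^{-1}\|_{\rm op}\le1/n$, so the sum contributes at most $C\kappa^2(d_\Lambda+nr^2)$. By (\ref{E-bias}), the squared norms of the two other terms are at most $C\kappa^2nr^2$ and $L^2/n$. Therefore
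\[
\E\left[h^2(\pi,\gamma_B)\right]\le C\left[\kappa^2\left(d_\Lambda+nr^2\right)+L^2/n\right],
\]
and (\ref{E-local}) follows from (\ref{E-clip}) and the triangle inequality.\cqfd

\subsection{Proof of Lemma~\ref{L-tau}}
We use $\Phi$ and $z_\theta$ as above and set $Z=v\cdot\psi$. For all real numbers $x$ and $q$, $x^2\min\{1,q^2\}\le\Phi(x)+\Phi(q)$. According to whether or not $|z_\theta|\le|\theta\cdot\psi|/2$, we also see that $\Phi(q_\theta)\le\Phi(\theta\cdot\psi)+4z_\theta^2$. For $|\theta|\le r$, these two inequalities give
\[
r^2\,\E\left[Z^2\min\{1,q_\theta^2\}\right]\le\E\left[\Phi(rZ)+\Phi(\theta\cdot\psi)+4z_\theta^2\right]\le r^2\left(2\tau^2(r)+4\omega^2(r)\right),
\]
hence $\kappa_{\Ball(r)}\le3\kappa(r)$.

The lower bound in (\ref{E-tau}) follows from $Z^2\min\{1,r^2Z^2\}\ge r^2Z^4/(1+r^2Z^2)$ and Jensen's inequality, since the right-hand side is a convex function of $Z^2$ and $\E[Z^2]=1$.

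For the upper bound, let $\Ball(t)\subset\Theta$. The square root of a density is nonnegative, so $1\pm tZ/2+z_{\pm tv}\ge0$. When $|Z|>4/t$, one of the two numbers $z_{\pm tv}$ is therefore at least $t|Z|/4$. Since $\|z_{\pm tv}\|_P\le t\omega(t)$, we obtain, for every $t>0$,
\[
\E\left[Z^2\one_{\{|Z|>4/t\}}\right]\le32\min\left\{1,\omega^2(t)\right\}.
\]
It remains to integrate, using the identity $\min\{1,r^2Z^2\}=32r^2\int_{4r}^{+\infty}\one_{\{|Z|>4/t\}}\,t^{-3}dt$.\cqfd

\subsection{Regularity of the toy models}
\begin{lemma}\label{L-toy}
Consider the model (\ref{E-toy}) with the uniform prior, $\rho\le1/2$ and $0<a\le\rho/2$. Let $g$ be either as in Section~\ref{S-toy} or given by (\ref{E-twobumps}) with $3\rho\le|\theta_1|\le1-\rho$. Then, for a universal constant $K$, Assumptions~\ref{A-model} and \ref{A-prior} hold with $L=0$, and $\kappa\le K\varphi$ on $[0,1]$.
\end{lemma}
{\em Proof:} The two bumps have disjoint supports, so $0\le g\le\eta\le1/4$. The gradient of $g$ vanishes on $\Ball(a/2)$ and is bounded by $C\eta/a\le C\varphi(a/2)$ elsewhere. Hence
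\[
|\nabla g(\theta)|\le C\varphi(|\theta|)\le C\qquad\mbox{and}\qquad|g(\theta)-\eta|\le C|\theta|.
\]
Let $\zeta_\theta$ be the square root of the density of ${\cal N}(\sigma\theta,I)$. Its first and second derivatives in unit directions are bounded in $\Ltwo$, independently of $d$. As an element of $\Ltwo(\R^d)\oplus\R$, $\sqrt{f_\theta}=(\sqrt{1-g^2}\,\zeta_\theta,\,g)$, so that
\[
\partial_v\sqrt{f_\theta}=\left(\sqrt{1-g^2}\;\partial_v\zeta_\theta-\frac{g\,\partial_vg}{\sqrt{1-g^2}}\,\zeta_\theta,\;\partial_vg\right).
\]
At $\theta=0$ this gives $\psi(x)=\sigma x$ on $\R^d$ and $\psi(*)=0$. Thus $\E[\psi\psi^\top]=(1-\eta^2)\sigma^2I=I$ and $\E[(v\cdot\psi)^4]=3\sigma^2\le4$, whence $\tau(t)\le2t\le2\varphi(t)$. The same formula shows that
\[
\left\|\partial_v\sqrt{f_\theta}-\partial_v\sqrt{f_0}\right\|\le C\left(|\theta|+|\nabla g(\theta)|\right)\le C\varphi(|\theta|).
\]
Therefore $\omega\le C\varphi$ and $h(\theta,\theta')\le C|\theta-\theta'|$. With $c_\theta=[(1-g^2(\theta))(1-\eta^2)]^{1/2}\ge15/16$, we have $c_\theta+\eta g(\theta)\le1$, so that
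\[
h^2(\theta,0)=1-c_\theta e^{-\sigma^2|\theta|^2/8}-\eta g(\theta)\ge c_\theta\left(1-e^{-|\theta|^2/8}\right)\ge|\theta|^2/10.
\]
This proves Assumption~\ref{A-model}. The prior has a constant density on $\Ball(1)$, not smaller than $2^{-d}\ge n^{-d}$, which gives Assumption~\ref{A-prior}.\cqfd

\section*{References}
{\small
\setlength{\parindent}{0pt}\setlength{\parskip}{1mm}

BARAUD, Y. and BIRG\'E, L. (2020). Robust Bayes-like estimation: Rho-Bayes estimation. {\it Ann. Statist.} {\bf48}, 3699-3720.

BELLONI, A. and CHERNOZHUKOV, V. (2009). On the computational complexity of MCMC-based estimators in large samples. {\it Ann. Statist.} {\bf37}, 2011-2055.

BIRG\'E, L. (2015). About the non-asymptotic behaviour of Bayes estimators. {\it J. Statist. Plann. Inference} {\bf166}, 67-77.

BONTEMPS, D. (2011). Bernstein--von Mises theorems for Gaussian regression with increasing number of regressors. {\it Ann. Statist.} {\bf39}, 2557-2584.

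BOUCHERON, S. and GASSIAT, E. (2009). A Bernstein--von Mises theorem for discrete probability distributions. {\it Electron. J. Stat.} {\bf3}, 114-148.

BRASCAMP, H.J. and LIEB, E.H. (1976). On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. {\it J. Funct. Anal.} {\bf22}, 366-389.

BRUNEL, V.-E. (2026). Bernstein--von Mises theorem for log-concave posteriors. ArXiv e-print 2602.10256.

GHOSAL, S. (1999). Asymptotic normality of posterior distributions in high-dimensional linear models. {\it Bernoulli} {\bf5}, 315-331.

GHOSAL, S. (2000). Asymptotic normality of posterior distributions for exponential families when the number of parameters tends to infinity. {\it J. Multivariate Anal.} {\bf74}, 49-68.

GHOSAL, S., GHOSH, J.K. and van der VAART, A.W. (2000). Convergence rates of posterior distributions. {\it Ann. Statist.} {\bf28}, 500-531.

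KASPRZAK, M.J., GIORDANO, R. and BRODERICK, T. (2022). How good is your Laplace approximation of the Bayesian posterior? ArXiv e-print 2209.14992.

KATSEVICH, A. (2023). Improved dimension dependence in the Bernstein--von Mises theorem via a new Laplace approximation bound. ArXiv e-print 2308.06899.

KATSEVICH, A. and SPOKOINY, V. (2025). A unified theory of the high-dimensional Laplace approximation with application to Bayesian inverse problems. ArXiv e-print 2509.07952.

Le CAM, L.M. (1970). On the assumptions used to prove asymptotic normality of maximum likelihood estimates. {\it Ann. Math. Statist.} {\bf41}, 802-828.

Le CAM, L.M. (1973). Convergence of estimates under dimensionality restrictions. {\it Ann. Statist.} {\bf1}, 38-53.

Le CAM, L.M. (1986). {\it Asymptotic Methods in Statistical Decision Theory}. Springer-Verlag, New York.

PANOV, M. and SPOKOINY, V. (2015). Finite sample Bernstein--von Mises theorem for semiparametric problems. {\it Bayesian Anal.} {\bf10}, 665-710.

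POLLARD, D. (1997). Another look at differentiability in quadratic mean. In {\it Festschrift for Lucien Le Cam}, 305-314. Springer-Verlag, New York.

S\'AENZ, M. and SUR, P. (2026). Characterizing finite-dimensional posterior marginals in high-dimensional GLMs via leave-one-out. ArXiv e-print 2601.00091.

SPOKOINY, V. (2013). Bernstein--von Mises theorem for growing parameter dimension. ArXiv e-print 1302.3430.

TALAGRAND, M. (2011). {\it Mean Field Models for Spin Glasses, Volume I}. Springer-Verlag, Berlin.

van der VAART, A.W. (1998). {\it Asymptotic Statistics}. Cambridge University Press, Cambridge.

WALKER, S. (2004). New approaches to Bayesian consistency. {\it Ann. Statist.} {\bf32}, 2028-2043.
}
\end{document}
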